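# Linear algebra in $V{\oplus}L$ and $V\#L$ by deforming a matrix to the shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cook and Fontes introduced theories $V{\oplus}L$ and $V\#L$ for the classes $\oplus L$ and DET. They showed that, in these theories, the Cayley–Hamilton theorem, the determinant axioms and cofactor expansion are equivalent and imply the hard matrix identities. We give a shorter argument that proves all these statements outright, which also answers their main open question. The argument uses one telescoping sum and the line joining a matrix to the nilpotent shift. We include short proofs of their definability and interpretation theorems.

## 1. Introduction

Throughout, $(R_0,V,T,C)$ is one of
$$(\mathbb Z_2,\ V^0(2),\ V{\oplus}L,\ \oplus L),\qquad(\mathbb Z,\ VTC^0,\ V\#L,\ \mathrm{DET}).$$
Here $\mathrm{DET}=AC^0(\#L)$, and $FC$ denotes the function class of $C$. Section 2 recalls $T$ and its universal extension $\overline T$, whose language we call $\mathcal L$.

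As in [CF, SC], the characteristic polynomial $\chi_A$ of an $n\times n$ matrix is defined by Berkowitz's algorithm [B], and $\det A=(-1)^n\chi_A(0)$. The principles in question are the following.

- **(i) Cayley–Hamilton.** $\chi_A(A)=0$.
- **(ii) Determinant axioms.** The function $\det$ is multilinear and alternating in rows and columns, and $\det I=1$.
- **(iii) Cofactor expansion.** $\det A=\sum_j(-1)^{i+j}a_{ij}\det A[i|j]$ for each row $i$, and likewise for columns. Here $A[i|j]$ is $A$ without row $i$ and column $j$.
- **(iv) Hard matrix identities.** For square matrices of the same size, $AB=I$ implies $BA=I$, $A^{\mathsf T}B^{\mathsf T}=I$, $(AZ=I\to Z=B)$ and $(AZ=0\to Z=0)$.

### Previous results

The main results of Cook and Fontes [CF] are these.

**Theorem A.** *$\overline T$ is conservative over $T$ and proves comprehension and induction for $\Sigma^B_0(\mathcal L)$ formulas. The provably total functions of $T$, those of $\overline T$, and the functions denoted by $\mathcal L$-terms are all exactly $FC$.*

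**Theorem B.** *$T$ proves, over $R_0$, that (i), (ii) and (iii) are equivalent and that each implies (iv).*

**Theorem C.** *Every theorem of Soltys's theory LAP, read over $R_0$, is provable in $\overline T$. When $R_0=\mathbb Z$, the statement must not contain field inverses, although its LAP proof may.*

Their proof of Theorem B takes the derivations of these implications in LAP, due to Soltys and Cook [SC], and transfers them through the two interpretations of Theorem C.

The principles themselves were known to be provable with polynomial-time reasoning [SC, J]. Tzameret and Cook [TC], building on Hrubeš and Tzameret [HT], proved Cayley–Hamilton and multiplicativity over $\mathbb Z$ in $VNC^2$. Their proof formalizes division elimination, homogenization and balancing of algebraic circuits, and they explain why it does not go through in $V\#L$. Provability in $T$ is the main open question of [CF], and [Ku] still lists it as open for $V\#L$. I know of no later solution.

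### What is new

**Theorem 1.** *$T$ proves (i), (ii), (iii), (iv) and $\det(AB)=\det A\det B$ over $R_0$.*

Theorem B follows at once. The proof of Theorem 1 uses no result about LAP, no interpretation of LAP and no transformation of circuits.

Here is the idea. Cayley–Hamilton for $A[1|1]$ easily gives that the *first column* of $\chi_A(A)$ vanishes. To reach the other columns, [SC] uses an induction hypothesis quantified over matrices, and $T$ is not known to prove such induction. But one column suffices if $e_1$ is a cyclic vector. If $N$ is the shift, then $N+t(A-N)$ and all its trailing submatrices have this property, as one sees at $t=0$. We therefore induct along a single chain of matrices and then put $t=1$.

Several ingredients have precedents. The first-column observation comes from [SC], as does the use of conjugation to pass between rows. Cyclic vectors are a classical route to Cayley–Hamilton, and [So] formalizes one version assuming a linear independence principle. Deforming to a convenient base point is Strassen's device for avoiding division [St], which Kaltofen applied to Krylov methods [Ka]. Polynomial matrices are formalized in LAP in [KK]. The new step is to use the deformation to remove the matrix quantifier from the induction.

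Sections 4 and 5 contain this argument. Sections 2 and 6 prove Theorems A and C for both rings at once, by condensed versions of the ideas of [CF, CN]. No result of [CF] or [SC] is assumed.

## 2. The theories, and the proof of Theorem A

We use the two-sorted logic of numbers and strings from [CN], with basic language $\mathcal L^2_A$. A $\Sigma^B_0$ formula has only bounded number quantifiers. A $\Sigma^B_1$ formula may also have a prefix of bounded existential string quantifiers. "Provably total" means $\Sigma^B_1$-definable. We use three standard facts, all of which [CF] also uses.

**(F1)** [CN, Chapters V and IX] The theory $V$ has a universal extension $\overline V$ by $\Sigma^B_1$-definable, provably polynomially bounded functions. Its language $\mathcal L_0$ denotes the functions of $FAC^0(2)$ or $FTC^0$, respectively, and is closed under bounded $\Sigma^B_0(\mathcal L_0)$ bit definitions. In $\overline V$, the $\Sigma^B_0(\mathcal L_0)$ formulas are equivalent to open formulas and satisfy induction.

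**(F2)** [CN, Chapter IX] The ring operations of $R_0$ and sums of lists are $\mathcal L_0$-functions. The theory $\overline V$ proves the integral domain laws and the recursion equations for sums. Integers are written in signed binary.

**(F3)** [BDHM, AO] The class $FC$ is the $AC^0$ closure of matrix powering over $R_0$, with the exponent in unary. It contains the $\mathcal L_0$-functions. These are facts about complexity classes and say nothing about provability.

The theory $T$ adds one axiom to $V$. It says that for every $k$ and every $n\times n$ matrix $X$ there is a polynomially bounded code for a list $Y_0,\dots,Y_k$ with
$$Y_0=I,\qquad Y_{j+1}=XY_j\quad(j<k).$$
The $\mathcal L_0$-symbols in this statement are eliminated through their definitions. Codes are canonical, so the list is unique by induction. Call it $\mathrm{Pow}(n,k,X)$.

Let $T_1$ be $\overline V$ with the defining axiom of $\mathrm{Pow}$ in open form, and let $\mathcal L_1=\mathcal L_0\cup\{\mathrm{Pow}\}$. Then $T_1$ extends $T$ by $\Sigma^B_1$ definitions. To obtain $\overline T$ and $\mathcal L$, repeatedly add, for each open formula $\varphi$ and each $\mathcal L^2_A$-term $b$, a symbol $F_{\varphi,b}$ with the axiom
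$$F_{\varphi,b}(\vec a)(z)\leftrightarrow z<b(\vec a)\wedge\varphi(z,\vec a).$$

**Proof of Theorem A.**

*Comprehension and induction.* Every term is provably bounded by an $\mathcal L^2_A$-term, and $\exists z{<}b\,\varphi$ is equivalent to $|F_{\varphi,b}|>0$. So every $\Sigma^B_0(\mathcal L)$ formula is equivalent to an open one, and comprehension follows. If $\varphi(0)$ holds and $\varphi(n)$ fails, the largest element of $\{z\le n:\varphi(z)\}$ violates the induction step. This proves induction.

*The functions of $\overline T$.* The $\mathcal L$-terms are thus closed under bounded $\Sigma^B_0$ definitions, and are generated by them from $\mathcal L_1$. By (F3) they denote exactly $FC$. Since $\overline T$ is universal, Herbrand's theorem expresses each provably total function by finitely many terms, selected by open conditions. Such a function is in $FC$.

*Returning to $T$.* We claim that for each $\mathcal L_1$-term $\tau(i,\vec a)$, the list $(\tau(i,\vec a))_{i<b}$ is given by an $\mathcal L_1$-term, provably in $T_1$.

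Use induction on $\tau$. Variables are immediate, and an $\mathcal L_0$-function can be applied itemwise to lists by (F1). For $\mathrm{Pow}$, we are given a list of arguments $(n_i,k_i,X_i)_{i<b}$. Let $m$ be the maximum of all the $n_i$ and $k_i$. Pad each $X_i$ with zeros to size $m$, and let $D$ be the block diagonal matrix with these blocks. In $D^j$, the position of $X_i$ is occupied by $X_i^j$. This follows by $\Sigma^B_0(\mathcal L_0)$ induction on $j\le k_i$, with the two lists of powers as parameters. So an $\mathcal L_0$-function reads the required list from $\mathrm{Pow}(bm,m,D)$, proving the claim.

For an open $\mathcal L_1$-formula $\varphi$, the set $\{z<b:\varphi(z)\}$ is an $\mathcal L_0$-function of $b$ and the lists of values of the terms in $\varphi$. By the claim, it is given by an $\mathcal L_1$-term. Hence each new symbol of $\mathcal L$ in turn can be defined by an $\mathcal L_1$-term for which $T_1$ proves its axiom. So $\overline T$ is an extension of $T$ by definitions, and is conservative. Every $\mathcal L$-term is a composition of polynomially bounded, provably total functions of $T$, and is therefore provably total in $T$. ∎

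Replacing terms by their $\Sigma^B_1$ graphs also shows that every $\Sigma^B_1(\mathcal L)$ formula is equivalent in $\overline T$ to a $\Sigma^B_1$ formula.

## 3. Matrices and polynomials in $\overline T$

From now on we reason in $\overline T$. Call an object *explicit* if an $\mathcal L$-term gives it from the parameters. By comprehension, an array with explicit dimensions and entries is explicit. Equations between explicit objects, with bounded quantifiers over indices, admit induction and the least number principle. Every induction on a number below is of this kind.

A *powering ring* is a commutative ring, with elements coded by strings, such that:

- membership and equality are given by $\Sigma^B_0(\mathcal L)$ formulas;
- the ring operations, sums of lists, and lists $I,A,\dots,A^k$ of matrix powers are explicit;
- $\overline T$ proves the ring laws, with equality a congruence, and the recursion equations for sums and powers.

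Thus $R_0$ is a powering ring. In any powering ring, induction on length gives the usual rules for splitting, shifting, reversing, exchanging and distributing finite sums. These give the ring laws for matrices and block multiplication. Induction on the exponent shows that $A^iA^j=A^{i+j}$ and that powering commutes with transposition and conjugation. The same inductions show that explicit ring homomorphisms preserve sums and matrix powers.

**Lemma 2.** *If $R$ is a powering ring, so is $R[t]$. Evaluation at $0$ and evaluation at $1$ are explicit homomorphisms $R[t]\to R$.*

*Proof.* Code polynomials by coefficient lists, ignoring trailing zeros. Sums are coefficientwise and products are convolutions. The evaluations take the constant coefficient and the sum of the coefficients. The ring and homomorphism laws follow from the rules for sums.

It remains to find the first $k$ powers of a matrix $X=\sum_{u\le d}X_ut^u$. Let $H$ be the block matrix over $R$ with $H_{uv}=X_{u-v}$ for $0\le u,v\le kd$, where out-of-range coefficients are zero. Put
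$$Y_j=\sum_{u\le kd}(H^j)_{u0}\,t^u.$$
Then $Y_0=I$. The equation $H^{j+1}=HH^j$ says that $Y_{j+1}$ is $XY_j$ with the terms of degree above $kd$ deleted. By induction $\deg Y_j\le jd$, so nothing is deleted when $j<k$. ∎

We apply this lemma only twice in succession, to $R_0$ and to $R_0[t]$.

**Berkowitz's definition.** The empty matrix has $\chi=1$. For $n\ge1$ write
$$A=\begin{pmatrix}a&r\\ s&M\end{pmatrix},\qquad \chi_M=\sum_jq_jx^j,$$
where $a$ is a scalar and $q_j=0$ outside $0\le j<n$. Then $\chi_A=\sum_{i\le n}p_ix^i$, where
$$p_i=q_{i-1}-aq_i-rv_i,\qquad v_i=\sum_{k\ge0}q_{i+k+1}M^ks.\tag{1}$$
This is Berkowitz's Toeplitz matrix acting on the vector $(q_j)$, written entry by entry.

To see that $\chi_A$ is explicit, let $A_{(k)}$ be the trailing (lower right) $k\times k$ submatrix of $A$. Let $C_k$ be the explicit matrix of the linear map (1) for $A_{(k)}$, padded with zeros to size $n+1$. Let $U$ have $C_k$ in block position $(k,k-1)$ for $1\le k\le n$, and zeros elsewhere. Then
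$$(U^k)_{k0}=C_k\,(U^{k-1})_{k-1,0}.\tag{2}$$
So the product $C_n\cdots C_1$ is explicit, and its first column lists the coefficients of $\chi_A$.

Induction along $A_{(0)},\dots,A_{(n)}$ shows that any two explicit solutions of the recursion agree. In particular, the padding and coding do not matter, and this is the polynomial used in [CF, SC]. The same induction shows that $\chi_A$ is monic of degree $n$ and that forming $\chi$ commutes with evaluation at $t=1$.

## 4. Cayley–Hamilton and similarity

Let $R$ be a powering ring.

**Lemma 3.** *In the notation of (1), if $\chi_M(M)=0$ then $\chi_A(A)e_1=0$.*

*Proof.* Put $w_i=\binom{q_i}{v_i}$ for $-1\le i\le n$. Since $v_{i-1}=q_is+Mv_i$, equation (1) gives
$$p_ie_1=w_{i-1}-Aw_i\qquad(0\le i\le n).$$
Multiply by $A^i$ and sum. The sum telescopes, and $w_n=0$, so
$$\chi_A(A)e_1=w_{-1}=\binom{0}{\chi_M(M)s}=0.\qquad∎$$

Let $N$ be the $n\times n$ shift, with $Ne_j=e_{j+1}$ for $j<n$ and $Ne_n=0$.

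**Lemma 4.** *Let $X$ be a matrix over $R[t]$ with $X|_{t=0}=N$. Let $f$ be a polynomial over $R[t]$ with $f(X)e_1=0$. Then $f(X)=0$. If also $\deg f<n$, then $f=0$.*

*Proof.* The matrix
$$K=(e_1\mid Xe_1\mid\dots\mid X^{n-1}e_1)$$
equals $I$ at $t=0$. Multiplying a nonzero matrix by $K$, on either side, therefore preserves its lowest nonzero term in $t$. So $K$ can be cancelled on either side.

The columns of $f(X)K$ are $X^jf(X)e_1=0$, and hence $f(X)=0$. If $\deg f<n$ and $c$ is the coefficient vector of $f$, then $Kc=f(X)e_1=0$, and hence $c=0$. ∎

**Proposition 5.** *Over every powering ring, $\chi_A(A)=0$.*

*Proof.* Put
$$X=N+t(A-N).\tag{3}$$
At $t=0$, each trailing submatrix $X_{(k)}$ is the $k\times k$ shift. We prove
$$\chi_{X_{(k)}}(X_{(k)})=0$$
by induction on $k\le n$. This is an equation between explicit matrices, with $X$ a fixed parameter. It is trivial for $k=0$. If it holds for $k$, Lemma 3 over $R[t]$ shows that $\chi_{X_{(k+1)}}(X_{(k+1)})$ kills $e_1$, and Lemma 4 shows that it is zero.

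Now take $k=n$ and put $t=1$. ∎

**Proposition 6.** *If $B=A^{\mathsf T}$, or if $B=QAQ'$ with $QQ'=Q'Q=I$, then $\chi_B=\chi_A$.*

*Proof.* Take $X$ as in (3), and let $Y$ be $X^{\mathsf T}$ or $QXQ'$, respectively. Proposition 5 over $R[t]$ gives $\chi_X(X)=0$ and $\chi_Y(Y)=0$. Transposing or conjugating the second equation gives $\chi_Y(X)=0$.

Both polynomials are monic of degree $n$. Their difference has degree less than $n$ and annihilates $X$, so it is zero by Lemma 4. Put $t=1$. ∎

## 5. Proof of Theorems 1 and B

Statement **(i)** is Proposition 5.

**(ii)** Taking $i=0$ in (1) gives
$$\det A=a\det M+(-1)^{n-1}rv_0.\tag{4}$$
Neither $M$ nor $v_0$ involves the first row $(a,r)$, so $\det$ is linear in that row. Equation (4) also gives $\det I=1$ by induction. By Proposition 6, conjugation by the matrix of the transposition $(1\ i)$ preserves $\det$. Hence $\det$ is linear in row $i$.

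Suppose that rows $i\ne j$ of $A$ are equal. Then row $i$ of the conjugate
$$(I-e_ie_j^{\mathsf T})\,A\,(I+e_ie_j^{\mathsf T})$$
is zero, so $\det A=0$. Putting $u+v$ in both rows and expanding now shows that exchanging two rows $u,v$ changes the sign. The statements for columns follow from $\det A^{\mathsf T}=\det A$.

**(iii)** Fix $i$, and let $B_j$ be $A$ with row $i$ replaced by $e_j^{\mathsf T}$. Linearity and induction on the number of summands give $\det A=\sum_ja_{ij}\det B_j$.

In $B_j$, move row $i$ to the top and column $j$ to the left by $(i-1)+(j-1)$ adjacent exchanges. Each intermediate matrix is an explicit reindexing of $B_j$, so induction on the number of exchanges applies. The final matrix has first row $e_1^{\mathsf T}$ and trailing block $A[i|j]$. By (4),
$$\det B_j=(-1)^{i+j}\det A[i|j].$$
Transposition gives the column expansion.

**(iv)** Suppose $AB=I$. By induction $A^iB^i=I$. Writing $\chi_B=\sum_ib_ix^i$, we get
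$$0=A^n\chi_B(B)=I-DA,\qquad\text{where } D=-\sum_{i<n}b_iA^{n-1-i}.$$
Thus $D=DAB=B$, and so $BA=I$. Transposing gives $A^{\mathsf T}B^{\mathsf T}=I$. The other two identities follow from $Z=B(AZ)$.

**Multiplicativity.** This part is not needed for Theorem B. Consider a block matrix $\begin{pmatrix}A&0\\ Z&B\end{pmatrix}$. Its deformation $X$, formed as in (3), is again block lower triangular, with diagonal blocks $X'$ and $X''$, say. By Proposition 5,
$$\chi_{X''}(X)\,\chi_{X'}(X)=\begin{pmatrix}*&0\\ *&0\end{pmatrix}\begin{pmatrix}0&0\\ *&*\end{pmatrix}=0.$$
Lemma 4, applied to $\chi_X-\chi_{X''}\chi_{X'}$, shows that this difference is zero. Putting $t=1$, the block matrix has determinant $\det A\det B$. By (ii),
$$\det A\det B=\det\begin{pmatrix}A&0\\-I&B\end{pmatrix}
=\det\begin{pmatrix}0&AB\\-I&B\end{pmatrix}
=\det\begin{pmatrix}AB&0\\B&I\end{pmatrix}=\det(AB).$$
The second equality adds a combination of the lower rows to each upper row in turn. The third replaces each pair of columns $(c_i,c_{n+i})$ by $(c_{n+i},-c_i)$. Again all intermediate matrices are explicit.

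We have worked in $\overline T$, which extends $T$ by definitions. Taking $R=R_0$ proves Theorem 1, and with it Theorem B. ∎

## 6. Proof of Theorem C

Nothing above depends on this section. We number the axioms of LAP as in [CF, Appendix B].

Let $\mathbb F$ be the fraction field of $R_0$. It is a powering ring. For $\mathbb Z_2$ there is nothing to prove. For $\mathbb Z$, code fractions by pairs with nonzero denominator, and compare them by cross-multiplication. Products of lists of integers are explicit, by (2) with $1\times1$ blocks. So any list of fractions $a_i/d_i$ can be written explicitly over the denominator $d=\prod_id_i\neq0$, with numerators $a_i\prod_{j\ne i}d_j$. Compute sums by adding numerators, and powers by $(B/d)^k=B^k/d^k$. Cross-multiplication verifies the recursion equations. Inversion is explicit too, with $0^{-1}=0$.

Interpret the indices of LAP as numbers and its field elements as elements of $\mathbb F$. Interpret a matrix as an array together with its dimensions, with out-of-range entries equal to $0$. Two matrices are equal when their dimensions and entries agree. For an $r\times c$ matrix $A$, interpret the zeroth power as $I_r$. For $k\ge1$, pad $A$ with zeros to a square, take the $k$th power, and keep the upper left $r\times c$ corner.

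Every LAP term is then explicit: conditional terms are definitions by cases, and $\lambda$-terms are arrays with explicit entries. Every LAP formula becomes a $\Sigma^B_0(\mathcal L)$ formula. The induction rule is therefore sound by Theorem A, and the matrix equality rule holds by definition. The axioms hold for the following reasons.

| Axioms | Content | Reason |
|---|---|---|
| A1–A5 | equality | the operations respect equality (sums and powers by induction) |
| A6–A17 | index arithmetic and cases | arithmetic in $V^0$ and the definitions |
| A18–A27 | field laws and cases | $\mathbb F$ is provably a field |
| A28–A29 | entries and dimensions | the definitions |
| A30–A34 | sum of all entries | splitting and exchanging sums |
| A35–A36 | powers | $A^0=I$ and $A^{k+1}=A^kA$; padded rows and columns stay zero for $k\ge1$ |

So $\overline T$ proves every theorem of LAP over $\mathbb F$. This settles the case $R_0=\mathbb Z_2$.

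For $R_0=\mathbb Z$, interpret inverse-free terms over $\mathbb Z$ in the same way. The map $a\mapsto a/1$ is an explicit injective homomorphism, so it preserves sums and powers. By induction on terms, it provably commutes with every inverse-free term. It therefore preserves and reflects every inverse-free LAP formula. An inverse-free theorem over $\mathbb F$ thus holds provably over $\mathbb Z$. ∎
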